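# The Vafa–Witten blowup formula for every simple gauge group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Qin proved the Vafa–Witten blowup formula for SU(2) and SO(3). We prove blowup formulae for every simple group and every flux through the exceptional curve. For moduli of bundles we obtain a closed product formula for virtual Hodge polynomials. For Uhlenbeck spaces of irreducible unobstructed bundles we determine the direct image of the intersection complex under the blowdown map. Its multiplicities are given by a level one character of the Langlands dual affine Lie algebra.

## 1. Introduction

Let $\phi:\hat X\to X$ be the blowup of a smooth complex projective surface at $x_0$, with exceptional curve $E$. Vafa and Witten [VW] predicted that the generating series of Euler numbers of instanton moduli spaces on $\hat X$ and $X$ differ by a universal factor, essentially a level one affine character. Li and Qin [LQ1] proved such a formula for the virtual Hodge polynomials of rank two Gieseker spaces, together with an analogue for Uhlenbeck spaces. They found the factors in closed form in [LQ2].

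### Previous results

*Type A.* Formulae in every rank are due to Yoshioka [Y], Göttsche [Gö] and Nakajima–Yoshioka [NY2]. Kuhn–Leigh–Tanaka [KLT] treated virtual $\chi_y$-genera. Jiang–Li–Zhao [JLZ] lifted the formula to an isomorphism of $\widehat{\mathfrak{gl}}_r$-modules. Baranovsky [Ba1] observed that smooth Gieseker spaces yield a formula for the intersection cohomology of Uhlenbeck spaces. These results rely on moduli of torsion-free sheaves, which do not provide resolutions for other groups.

*Other groups.* Kapranov [Kap] treated uncompactified moduli spaces for simply connected groups. He expressed the universal factor through affine Hall–Littlewood sums. Its Euler specialization is a theta function, without the eta functions that S-duality requires. The full factor for all groups was predicted by Wu [Wu, (3.11), (4.12)]. Uhlenbeck spaces on the blown-up plane appear under additional assumptions in [NY1, §9], and a related decomposition for zastava spaces is conjectured in [BF]. To my knowledge, no blowup formula with the predicted factor has been proved outside type A.

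### Notation

Let $G$ be a simple complex group of adjoint type, with Lie algebra $\mathfrak g$, Weyl group $W$, coweight lattice $\Lambda$ and **dual** Coxeter number $h$. Let $\Phi\subset\Lambda$ be the set of **coroots**, with simple coroots $\alpha_1,\dots,\alpha_\ell$. Let $\operatorname{ht}$ be the linear form with $\operatorname{ht}\alpha_i=1$. Normalize short coroots to have $|\alpha|^2=2$, and put $\nu_\alpha=|\alpha|^2/2$.

The instanton number of a $G$-bundle is $k(P)=c_2(\operatorname{ad}P)/2h$. On a regular two-dimensional scheme, $G$-bundles extend uniquely across finitely many closed points of codimension two [CS, Thm. 6.13]. So a bundle $\hat P$ on $\hat X$ determines a bundle $P$ on $X$, its *descent*. The *type* of $\hat P$ is the topological type $a\in\Lambda/\mathbb Z\Phi$ of $\hat P|_E$. Put $k_a=\min_{\lambda\in a}|\lambda|^2/2$.

Write $e(\cdot)$ for the virtual Hodge polynomial in $x,y$, extended as usual to finite type stacks with affine stabilizers. Put $L=xy$, $Q=L^hq$, and

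$$\Theta_a=\sum_{\lambda\in a}L^{-\operatorname{ht}\lambda}Q^{|\lambda|^2/2},$$

$$\mathsf B_a=\Theta_a\prod_{\alpha\in\Phi_+}\prod_{n\ge1}\frac{1-L^{-\operatorname{ht}\alpha}Q^{n\nu_\alpha}}{1-L^{1-\operatorname{ht}\alpha}Q^{n\nu_\alpha}},\qquad 
\mathsf V_a=\frac{\Theta_a}{\prod_{i=1}^\ell\prod_{n\ge1}(1-Q^{n\nu_{\alpha_i}})}.$$

The series $\mathsf V_a$ is a specialization of a level one character of the Langlands dual of $\hat{\mathfrak g}$ [Kac, §12.13].

### New results

**Theorem 1.** *Let $\mathfrak M$ be any locally closed finite type substack of the stack of $G$-bundles on $X$. Let $\hat{\mathfrak M}_a^j$ consist of the bundles $\hat P$ of type $a$ whose descent $P$ lies in $\mathfrak M$ and satisfies $k(\hat P)-k(P)=j$. Then*
$$\sum_j e(\hat{\mathfrak M}^j_a)\,q^j=\mathsf B_a\cdot e(\mathfrak M).$$

No stability or smoothness is assumed. Adding the symmetric-product strata of an Uhlenbeck space changes the factor to $\mathsf B_a/(1-Lq)$. For $G=PGL_2$ this is [LQ1, Theorem B]. For $a=0$, Theorem 1 evaluates Kapranov's function in closed form.

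The main theorem concerns intersection cohomology. Fix a polarization $H$ on $X$. Call $P$ *regular* if it is slope-stable, $\operatorname{Aut}P=1$, and $H^2(\operatorname{ad}P)=0$. Let $M^k$ be the moduli space of regular bundles of instanton number $k$. Let $\hat M^k_a$ parametrize the bundles on $\hat X$ of type $a$ and instanton number $k$ with regular descent.

Write $\mathcal U^m$ for the normalized Uhlenbeck space of framed $G$-bundles of charge $m$ on the plane. Write $\mathcal I_U$ for the intersection complex of $U$ in mixed Hodge modules, normalized to be $\mathbb Q$ in degree zero on the smooth locus.

**Theorem 2.** *(i) There are normal quasi-projective varieties $U^k\supset M^k$ and $\hat U^k_a\supset\hat M^k_a$, possibly disconnected, with sets of points*
$$\coprod_{m\ge0}M^{k-m}\times\operatorname{Sym}^mX,\qquad \coprod_{m\ge0}\hat M_a^{k-m}\times\operatorname{Sym}^m\hat X .$$
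*Near $(P,\sum m_ip_i)$, each is étale locally isomorphic to $H^1(\operatorname{ad}P)\times\prod_i\mathcal U^{m_i}$. There is a projective morphism*
$$\pi:\hat U_a^{k+k_a}\to U^k,\qquad(\hat P,\hat Z)\mapsto\big(P,\ \phi_*\hat Z+(k(\hat P)-k(P)-k_a)\,x_0\big),$$
*and there are finite injective morphisms $i_j:U^{k-j}\to U^k$, $(P,Z)\mapsto(P,Z+jx_0)$.*

*(ii) Write $\mathsf V_a=\sum_{j,c}b_{j,c}L^cq^{k_a+j}$. Then*
$$R\pi_*\mathcal I_{\hat U_a^{k+k_a}}\;\cong\;\bigoplus_{j,c}\big(i_{j*}\mathcal I_{U^{k-j}}(-c)[-2c]\big)^{\oplus b_{j,c}}.$$

Taking cohomology gives isomorphisms of mixed Hodge structures
$$IH^n(\hat U_a^{k+k_a})\cong\bigoplus_{j,c}IH^{n-2c}(U^{k-j})(-c)^{\oplus b_{j,c}},$$
and likewise with compact supports. For intersection Euler numbers we obtain

$$\sum_k I\chi(\hat U^k_a)\,q^k=\frac{\sum_{\lambda\in a}q^{|\lambda|^2/2}}{\prod_{n\ge1}(1-q^n)^{\ell_{\rm long}}(1-q^{rn})^{\ell_{\rm short}}}\;\sum_k I\chi(U^k)\,q^k .$$

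Here $r$ is the lacing number, and $\ell_{\rm long},\ell_{\rm short}$ count the long and short simple roots of $G$. Up to the standard leading power of $q$, this is the factor $\hat\vartheta_a$ predicted in [Wu, (4.5), (4.12)]. For $E_8$ it is $1+248q+4124q^2+\cdots$. The extra power of $\eta$ in Li–Qin's Gieseker formula is the Hilbert-scheme factor by which Gieseker and Uhlenbeck spaces differ [Ba1].

**Scope.** The class $v(P)\in H^2(X,\pi_1G)$ is locally constant on $U^k$, so everything holds for each $v$ separately. If all semistable bundles of class $v$ are regular, the corresponding spaces are projective, by semistable reduction [Bal]. Otherwise they may be only partial compactifications, and Theorem 2 makes no claim about reducible or obstructed bundles. Regular bundles exist for every $G$: on a K3 or del Pezzo surface, any stable rank two bundle induces one through the principal homomorphism $PGL_2\to G$.

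**Credits for methods.** Section 2 uses Kapranov's idea of a Kac–Moody Eisenstein series. The link between level one Hall–Littlewood functions and Cherednik's identity is due to Viswanath and Sharma–Viswanath [V, SV]. Section 3 builds on the framed spaces of Braverman–Finkelberg–Gaitsgory [BFG]. Other constructions of Uhlenbeck spaces, and the use of bundles on punctured surfaces, are found in [Bal, Ba2].

## 2. Proof of Theorem 1

We repeatedly use the following fact. If $f$ is an étale locally trivial fibration with fibre $F$ and connected structure group, then $R^if_!\mathbb Q$ is the constant variation with fibre $H^i_c(F)$. In particular $e$ is multiplicative in such fibrations.

### 2.1 Reduction to a local problem

Let $F_a^k$ be the space of $G$-bundles of type $a$ and instanton number $k$ on the blowup of $\mathbb P^2$, trivialized away from $E$. It is of finite type by Lemma 2.1 below.

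Let $\mathcal P$ be a $G$-bundle on $X\times S$, with $S$ affine. As $G$ is smooth, $\mathcal P$ is isomorphic to the pullback of $\mathcal P_{x_0}$ on the formal neighbourhood of $x_0\times S$. By Beauville–Laszlo gluing, the modifications of $\phi^*\mathcal P$ along $E$ that have type $a$ and raise the instanton number by $j$ form the bundle
$$\mathcal P_{x_0}\times^GF^j_a\to S. \tag{2.1}$$
After stratifying $\mathfrak M$ by quotients of varieties by $GL_N$, it therefore suffices to prove
$$\sum_k e(F_a^k)q^k=\mathsf B_a. \tag{2.2}$$

### 2.2 Sections of the affine flag bundle

Fix a maximal torus and Borel subgroup $T\subset B$. The blowup of $\mathbb A^2$ is the total space of $\mathcal O_E(-1)$. Twist the affine Grassmannian and affine flag variety of $G$ by this line bundle, acting through loop rotation. This gives bundles $\mathcal Gr$ and $\mathcal Fl$ over $E$.

Sections of $\mathcal Gr$ are bundles trivialized away from $E$. Sections of $\mathcal Fl$ are such bundles together with a $B$-reduction along $E$.

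For $0\le i\le\ell$ let $\mathcal Fl\to\mathcal Fl_i$ be the standard $\mathbb P^1$-fibration, with fibre $C_i$ and relative tangent bundle $\mathcal T_i$. Let $\beta_1,\dots,\beta_\ell$ be the simple roots, $\beta_{\max}$ the highest root, and $\theta$ its coroot.

The *degree* of a section is $\mu=(\lambda,k)$, where $k$ is the instanton number and $\lambda\in\Lambda$ is defined by $\langle\beta_i,\lambda\rangle=\deg\mathcal T_i$ for $i\ge1$. By Riemann–Roch, $2hk$ is the degree of the determinant line bundle of the adjoint representation. This line bundle is relatively ample on $\mathcal Gr$, of level $2h$ [KNR]. So degrees extend additively to all curves. The standard description of the affine flag variety gives the following.

* The curve $C_i$ has degree $\tilde\alpha_i$, where $\tilde\alpha_i=(\alpha_i,0)$ for $i\ge1$ and $\tilde\alpha_0=(-\theta,1)$. The homology $H_2$ of each component is generated by one section and the $C_i$. Hence the degree of a section determines its homology class.
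* On a section, $\mathcal T_i$ has degree $d_i(\mu)$, where $d_i(\mu)=\langle\beta_i,\lambda\rangle$ for $i\ge1$ and $d_0(\mu)=-\langle\beta_{\max},\lambda\rangle-1$. The term $-1$ is $E^2$.
* The $T$-fixed points define sections of degrees $(\lambda,|\lambda|^2/2)$, finitely many for each $\lambda$.

Put $s_i\mu=\mu-d_i(\mu)\tilde\alpha_i$. These reflections generate an action of the affine Weyl group $W_{\rm aff}$. It preserves $k-|\lambda|^2/2$ and is transitive on the $\lambda$ in a given coset $a$.

Let $\lambda_a\in a$ be the element that is zero or antidominant minuscule, and let $\mu_a=(\lambda_a,k_a)$. Put $\Gamma=\sum_i\mathbb N\tilde\alpha_i$. Since all $d_i(\mu_a)\le0$, we have $W_{\rm aff}\mu_a\subset\mu_a+\Gamma$.

**Lemma 2.1.** *For $\lambda\in a$, the space $\operatorname{Sec}_\mu$ of sections of degree $\mu=(\lambda,k)$ is of finite type, and is empty unless $\mu\in\mu_a+\Gamma$. Each $F_a^k$ is of finite type.*

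*Proof.* A section lies generically in one twisted Iwahori orbit. A suitable cocharacter of $T\times\mathbb G_m^{\rm rot}$ contracts this orbit to its fixed section. The limit cycle of our section is this fixed section plus an effective vertical curve. Hence $\mu\in(\lambda',|\lambda'|^2/2)+\Gamma$, where $\lambda'$ belongs to the fixed section.

This proves the support statement. It also gives $|\lambda'|^2/2\le k$, so only finitely many orbits occur for a given $k$. Sections of fixed class in a projective bundle of Schubert varieties form a scheme of finite type. The same conclusion holds for $\mathcal Gr$, because every $G$-bundle on $E$ has a $B$-reduction. ∎

### 2.3 The Eisenstein series

Write $z^{(\lambda,k)}=z^\lambda Q^k$ and $\operatorname{ht}(\lambda,k)=\operatorname{ht}\lambda+hk$. Since $\operatorname{ht}\theta=h-1$, every $\tilde\alpha_i$ has height one. Summing over positive roots gives
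$$\operatorname{ht}\mu_a=\tfrac12\sum_{\beta>0}\langle\beta,\lambda_a\rangle\big(\langle\beta,\lambda_a\rangle+1\big)=0.$$
Define
$$\mathcal E_a=\sum_{\mu\in\mu_a+\Gamma}e(\operatorname{Sec}_\mu)L^{-\operatorname{ht}\mu}z^\mu,\qquad \vartheta_a=\sum_{\lambda\in a}z^\lambda Q^{|\lambda|^2/2},\qquad D=\prod_{\tilde\alpha>0}\frac{1-z^{\tilde\alpha}}{1-Lz^{\tilde\alpha}}.$$
The product runs over the positive real affine coroots $(\alpha,n\nu_\alpha)$: either $n>0$ and $\alpha\in\Phi$, or $n=0$ and $\alpha\in\Phi_+$. Let $\langle\cdot\rangle$ denote the coefficient of $z^0$, a series in $Q$. Put
$$W(L)=e(G/B)=\prod_{\alpha\in\Phi_+}\frac{1-L^{\operatorname{ht}\alpha+1}}{1-L^{\operatorname{ht}\alpha}}.$$

**Proposition 2.2.** *We have $\mathcal E_a=W(L)\,D\,\vartheta_a/\langle D\vartheta_0\rangle$. A section of degree $(\lambda_a,k)$ has $k=k_a$.*

*Proof.* Fix $i$ and put $w=z^{\tilde\alpha_i}$. The preimage in $\mathcal Fl$ of a section of $\mathcal Fl_i$ is a Hirzebruch surface $\mathbb F_n$. Let $\mu$ be the degree of a section of self-intersection $-n$, so that $s_i\mu=\mu+n\tilde\alpha_i$.

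The other sections have degrees $s_i\mu+j\tilde\alpha_i$ with $j\ge0$. They correspond to coprime pairs of binary forms of degrees $(j,n+j)$, up to scale. Extracting greatest common divisors, as in [LQ2], gives their virtual Hodge polynomials: $L^{n+1}$ for $j=0$, and $L^{n+2j+1}-L^{n+2j-1}$ for $j>0$.

This surface thus contributes $L^{-\operatorname{ht}\mu}\big(z^\mu+z^{s_i\mu}\frac{L-w}{1-Lw}\big)$ to $\mathcal E_a$. After multiplication by $\frac{1-Lw}{1-w}$, the bracket becomes
$$z^\mu\frac{1-Lw}{1-w}+z^{s_i\mu}\frac{1-Lw^{-1}}{1-w^{-1}},$$
which is an $s_i$-invariant Laurent polynomial.

Now stratify the sections of $\mathcal Fl_i$ by $n$. The group $\operatorname{Aut}(\mathbb F_n/E)$ is connected, and each coefficient involves only a finite type space by Lemma 2.1. Hence $\mathcal E_a\frac{1-Lw}{1-w}$ is $s_i$-invariant. The linear part of $s_i$ permutes the remaining factors of $D$. So $\mathcal E_a/D$ is $W_{\rm aff}$-invariant, and
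$$\mathcal E_a=c_a(Q)\,D\,\vartheta_a$$
for some power series $c_a$.

A $B$-bundle of degree zero on $E$ is trivial. A $G$-bundle trivial on $E$ is trivial on the formal neighbourhood of $E$, and so is a pullback. Thus sections with $\lambda=0$ have $k=0$ and form $G/B$. This gives $\langle\mathcal E_0\rangle=W(L)$, which determines $c_0$.

Finally, right multiplication by a suitable element normalizing the Iwahori subgroup maps the neutral component of $\mathcal Fl$ onto the component $a$. It commutes with loop rotation and permutes the fibrations $\mathcal Fl\to\mathcal Fl_i$. The induced affine map on degrees therefore permutes the $\tilde\alpha_i$ and the $d_i$. It sends $0$ to the degree of a fixed section with all $d_i\le0$, that is, to $\mu_a$.

Its linear part fixes $D$ and $Q$. As $\operatorname{ht}\mu_a=0$, it carries $\mathcal E_0,\vartheta_0$ to $\mathcal E_a,\vartheta_a$. Hence $c_a=c_0$, and the last assertion follows from the case $a=0$. ∎

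Cherednik's difference Macdonald–Mehta identity [Ch, Thm. 1.1], with all parameters $t_\alpha$ equal to $L$, gives
$$\langle D\vartheta_0\rangle=\prod_{\alpha\in\Phi_+}\prod_{n\ge1}\frac{1-L^{\operatorname{ht}\alpha}Q^{n\nu_\alpha}}{1-L^{\operatorname{ht}\alpha+1}Q^{n\nu_\alpha}}. \tag{2.3}$$
Cherednik uses the symmetric weight $\Delta=D\prod_{\alpha>0}\frac{1-z^{-\alpha}}{1-Lz^{-\alpha}}$ and obtains $|W|$ times the product over $n\ge0$. This is equivalent to (2.3), because $\sum_{w\in W}w(D)=W(L)\Delta$.

### 2.4 Forgetting the reduction

Put $D_0=\prod_{\alpha\in\Phi_+}\frac{1-z^\alpha}{1-Lz^\alpha}$. For a $G$-bundle $\mathcal V$ on $E$ let
$$\operatorname{Eis}(\mathcal V)=\sum_\lambda e(\text{$B$-reductions of degree }\lambda)\,L^{-\operatorname{ht}\lambda}z^\lambda .$$

**Lemma 2.3.** *$\operatorname{Eis}(\mathcal V)/D_0$ is a Laurent polynomial. Its value at $z^\lambda=L^{-\operatorname{ht}\lambda}$ is $W(L)$.*

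*Proof.* The argument above shows that this series is $W$-invariant. Degrees of reductions are bounded below in the dominance order, so it is a Laurent polynomial.

A $B$-bundle of antidominant degree on $\mathbb P^1$ is induced from $T$. So exactly one antidominant degree $\eta$ occurs, namely the splitting type of $\mathcal V$. The reductions of degree $\eta$ form one $\operatorname{Aut}\mathcal V$-orbit, the flag variety of the centralizer of $\eta$. Call its Hodge polynomial $W_\eta(L)$.

A $W$-invariant Laurent polynomial $f$ is determined by the antidominant coefficients of $fD_0$, as one sees from an exponent of minimal height. We claim that
$$\operatorname{Eis}(\mathcal V)/D_0=L^{-\operatorname{ht}\eta}\sum_{w\in W}w(z^\eta D_0^{-1}). \tag{2.4}$$
Indeed, $D_0$ times the sum is
$$\sum_w z^{w\eta}\prod_{\alpha>0,\ w^{-1}\alpha<0}\frac{L-z^\alpha}{1-Lz^\alpha}.$$
An antidominant exponent $\lambda$ in the $w$-th term satisfies $\lambda\le w^{-1}\lambda\le\eta\le w\eta\le\lambda$. So $\lambda=\eta=w\eta$, and the total coefficient is $W_\eta(L)$. This proves (2.4).

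At $z^\lambda=L^{-\operatorname{ht}\lambda}$, the $w$-th term of (2.4) vanishes if $w\Phi_+$ contains a simple coroot. Only the longest element survives, and it contributes $W(L)$. ∎

Stratify $F_a^k$ by the splitting type on $E$. Automorphism groups of $G$-bundles on $\mathbb P^1$ are connected, so Lemma 2.3 gives
$$W(L)\sum_ke(F_a^k)q^k=(\mathcal E_a/D_0)\big|_{z^\lambda=L^{-\operatorname{ht}\lambda}}.$$
Under this substitution $\vartheta_a$ becomes $\Theta_a$, and $D/D_0$ becomes
$$\prod_{\alpha\in\Phi_+}\prod_{n\ge1}\frac{(1-L^{-\operatorname{ht}\alpha}Q^{n\nu_\alpha})(1-L^{\operatorname{ht}\alpha}Q^{n\nu_\alpha})}{(1-L^{1-\operatorname{ht}\alpha}Q^{n\nu_\alpha})(1-L^{1+\operatorname{ht}\alpha}Q^{n\nu_\alpha})}.$$
Proposition 2.2 and (2.3) now give (2.2). This proves Theorem 1. ∎

For $PGL_2$ we get $\mathsf B_0=1+(L^2+L^3)q+(L^5+L^4-L^3-L^2)q^2+\cdots$, in agreement with [LQ1, Remark 4.22].

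## 3. Uhlenbeck spaces and their local structure

In this section $Y$ is any polarized smooth projective surface, and $M^k$ is its moduli space of regular bundles. It is a smooth quasi-projective fine moduli space [GS], of pure dimension $2hk-\chi(\mathcal O_Y)\dim G$. For a stable bundle $P$, the bundle $\operatorname{ad}P$ is polystable [RS], and every subsheaf that is generically a proper parabolic subalgebra has negative degree.

The quotient $GL(\mathfrak g)/G$ is affine and $G\subset SL(\mathfrak g)$. So we can choose invariant multilinear forms $\tau=(\tau_1,\dots,\tau_s)$ on $\mathfrak g$, with $\tau_1$ a volume form, whose stabilizer is $G$ and whose orbit is closed in $\{\tau_1\neq0\}$. We regard a $G$-bundle as a vector bundle with forms lying in this orbit.

### 3.1 Families

Let $S$ be a normal integral excellent $\mathbb C$-scheme. A *family* over $S$ is a $G$-bundle $\mathcal P$ on $Y_S\setminus\Sigma$, where $\Sigma$ is closed, finite over $S$, and disjoint from the generic fibre. Disconnected bases are treated componentwise.

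Each fibre extends to a bundle $P_s$ on the whole surface. The adjoint bundle extends to a reflexive sheaf $\mathcal A$ with forms $\tau$. We take $\Sigma$ to be the locus where $\mathcal A$ is not locally free. To pull back a family, we pull back the bundle and then extend it over the new generic fibre. A *framed family* is a family on $\mathbb P^2$ that is defined and trivialized along the line at infinity.

An *arc* is a family over $K[[t]]$, with $K$ algebraically closed. Then $\mathcal A$ is flat, and its special fibre $\mathcal A_0$ is torsion-free with double dual $\operatorname{ad}P_0$. The *cycle* of the arc is the cycle of $\operatorname{ad}P_0/\mathcal A_0$. Its degree is $2h\,(k(P_{\rm gen})-k(P_0))$.

**Lemma 3.1.** *(a) For two families with stable fibres, or two framed families, an isomorphism of generic fibres extends to an isomorphism of families.*

*(b) In any family, the set of $s$ with $P_s$ regular is open.*

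*Proof.* (a) The scheme of isomorphisms is affine over $Y_S\setminus(\Sigma\cup\Sigma')$. By normality it suffices to extend at the generic point of the special fibre of an arc.

In the framed case, the leading term of a pole would be a nonzero homomorphism of bundles that are trivial on the line at infinity, vanishing on that line. No such homomorphism exists.

In the stable case, identify the generic fibres of $\mathcal A$ and $\mathcal A'$. Let $F^i\subset\mathcal A_0$ be the image of $\mathcal A\cap t^i\mathcal A'$, and define $F'^i\subset\mathcal A'_0$ symmetrically. Then $\operatorname{gr}_F^i\cong\operatorname{gr}_{F'}^{-i}$, so
$$\sum_i\deg F^i+\sum_i\deg F'^i=0.$$
All terms are $\le0$ by semistability, so $\deg F^0=0$. By the Cartan decomposition, $F^0$ is generically a parabolic subalgebra, and it is proper unless the isomorphism extends. Stability finishes the proof.

(b) The set is constructible, so it suffices to check generization along arcs. Destabilizing reductions and nonzero sections of $\operatorname{ad}P\otimes\omega_Y$ specialize. An automorphism of a stable generic fibre has finite order and extends by (a). It is therefore trivial if its specialization is trivial. ∎

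### 3.2 Ambient spaces

Let $N^k$ be the projective Donaldson–Uhlenbeck space of slope-semistable sheaves of rank $\dim\mathfrak g$, trivial determinant and $c_2=2hk$ [HL, §8.2]. Its points are pairs consisting of a polystable bundle and an effective zero-cycle. Flat families have classifying maps. A sheaf $F$ with polystable double dual maps to $(F^{**},[F^{**}/F])$.

The adjoint map $M^k\to N^k$ is quasi-finite, since $H^1(\operatorname{ad}P)\to H^1(\mathcal End(\operatorname{ad}P))$ is injective. Let $\bar U^k$ be the normalization of $N^k$ in $M^k$. It is normal, finite over $N^k$, and contains $M^k$ as a dense open set.

**Lemma 3.2.** *A family over $S$ with regular fibres and generic instanton number $k$ defines a morphism $S\to\bar U^k$.*

*Proof.* The closure of the graph of the rational classifying map is proper and birational over $S$. Each of its points above $s$ is the limit of an arc. So it lies over one of the finitely many points $(\operatorname{ad}P_s,C)$ of $N^k$ with $C$ supported on $\Sigma_s$. Apply Zariski's main theorem. ∎

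We use the following facts from [BFG]. The space $\operatorname{Bun}^m$ of framed $G$-bundles of charge $m$ is smooth and irreducible of dimension $2hm$. Its closure in the affine ADHM space for $SL(\mathfrak g)$ consists of the pairs $(\operatorname{ad}P,2hZ)$ with $P\in\operatorname{Bun}^{m-j}$ and $Z\in\operatorname{Sym}^j\mathbb A^2$.

Let $\mathcal U^m$ be the normalization of this closure. Its boundary has codimension at least $2h-2\ge2$. Dilations grade its coordinate ring nonnegatively, with $\mathbb C$ in degree zero. So they contract $\mathcal U^m$ to a point $0$, the only point whose cycle is $2hm$ times the origin.

The ADHM monad defines a vector bundle away from the support of the cycle. It descends to the affine quotient by Kempf's lemma, because stabilizers of closed orbits act trivially on its fibres. The forms $\tau$ extend over $\mathcal U^m$ by normality. Thus $\mathcal U^m$ carries a universal framed family.

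### 3.3 The local model

**Proposition 3.3.** *Let $K\supset\mathbb C$ be a field, $P$ a regular bundle on $Y_K$, and $Z=\sum m_ip_i$ an effective zero-cycle. Let $K_i$ be the residue field of $p_i$, and assume that each $P|_{p_i}$ is trivial. Put $k=k(P)+\deg Z$. There is a point $u(P,Z)\in\bar U^k(K)$ with the following properties.*

*(a) The completed local ring of $\bar U^k_K$ at $u(P,Z)$ is $K$-isomorphic to the completed local ring at the origin of*
$$\Xi=H^1(\operatorname{ad}P)\times\prod_i\operatorname{Res}_{K_i/K}\mathcal U^{m_i}_{K_i}.$$

*(b) The cycle of any arc with regular fibres is divisible by $2h$. An arc with special fibre $P$ and cycle $2hZ$ has limit $u(P,Z)$. Conversely, for $K$ algebraically closed, every $K[[t]]$-point of $\bar U^k$ that is generically in $M^k$ and has limit $u(P,Z)$ comes from such an arc.*

*Proof.* **Step 1: deformations on the punctured surface.** Let $Y^\circ=Y_K\setminus\{p_i\}$. Choose formal coordinates $t_1,t_2$ at each $p_i$, and trivialize $P$ on the formal disc. Let $\Delta_i$ be the punctured formal disc.

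On Artin local $K$-algebras with residue field $K$, let $\operatorname{Def}$ be the deformation functor of $P|_{Y^\circ}$. Let $\operatorname{Def}_i$ be the functor of framed deformations of the trivial bundle on $\mathbb P^2_{K_i}\setminus0$. They are controlled by $H^*(Y^\circ,\operatorname{ad}P)$ and $H^*(\mathbb P^2_{K_i}\setminus0,\mathfrak g(-1))$.

Regularity and the local cohomology sequences show that $H^0=H^2=0$ in both cases. They also give
$$0\to H^1(Y_K,\operatorname{ad}P)\to H^1(Y^\circ,\operatorname{ad}P)\to\bigoplus_iH^1(\Delta_i,\mathfrak g\otimes\mathcal O)\to0, \tag{3.1}$$
$$H^1(\mathbb P^2_{K_i}\setminus0,\mathfrak g(-1))\cong H^1(\Delta_i,\mathfrak g\otimes\mathcal O). \tag{3.2}$$

The space $V=H^1(Y^\circ,\operatorname{ad}P)$ has countable dimension. Schlessinger's construction, applied one basis vector at a time, identifies $\operatorname{Def}$ with $A\mapsto V\otimes\mathfrak m_A$. This is an increasing union of functors represented by Artin rings $A_n$, with surjections $A_{n+1}\to A_n$.

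By (3.2) and the vanishing of obstructions, we can choose, inductively in $n$, framed deformations over $A_n$ together with isomorphisms to the universal deformation on $\Delta_i$. We obtain maps $r_i:\operatorname{Def}\to\operatorname{Def}_i$ and natural isomorphisms $\xi|_{\Delta_i}\cong r_i(\xi)|_{\Delta_i}$.

Choose a linear retraction $V\to H^1(Y_K,\operatorname{ad}P)$. The resulting map
$$\operatorname{Def}(A)\to\big(H^1(Y_K,\operatorname{ad}P)\otimes\mathfrak m_A\big)\times\prod_i\operatorname{Def}_i(A) \tag{3.3}$$
is bijective on tangent spaces, by (3.1) and (3.2). Induction on small extensions shows that it is bijective for all $A$.

**Step 2: algebraization.** Let $R$ be a complete normal noetherian local $K$-algebra with residue field $K$, and let $R_i=R\otimes_KK_i$. Let $\xi\in\varprojlim\operatorname{Def}(R/\mathfrak m^n)$. We claim:

*The element $\xi$ is the completion of a family over $R$ if and only if each $r_i(\xi)$ is the completion of a framed family over $R_i$. The associated sheaves may be taken to have the same pullback to $R_i[[t_1,t_2]]$.*

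Suppose the framed families exist, with sheaves $\mathcal A_i$. For each $n$, glue the pullback of $\mathcal A_i/\mathfrak m^n\mathcal A_i$ to the formal disc with $\operatorname{ad}\xi\bmod\mathfrak m^n$, along $\Delta_i$. Formal gluing of coherent sheaves requires no flatness over the base. Grothendieck's existence theorem algebraizes this system to a coherent sheaf $\mathcal A$ on $Y_R$, with forms $\tau$.

The completed stalk of $\mathcal A$ at $p_i$ is that of $\mathcal A_i$ at the origin. At all other closed points, $(\mathcal A,\tau)$ is a $G$-bundle. The locus $\Sigma$ where $\mathcal A$ is not locally free is proper over $R$ with finite special fibre, hence finite. By faithful flatness of completion, $\mathcal A$ is reflexive, $\Sigma$ misses the generic fibre, and $(\mathcal A,\tau)$ is a $G$-bundle off $\Sigma$. This is the required family.

The converse is the same argument with the two surfaces exchanged.

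**Step 3: the completion determines the fibres.** Choose an ample curve in $Y^\circ$; in the framed case take the line at infinity. If two families have isomorphic completions, Grothendieck's existence theorem gives compatible isomorphisms on all thickenings of this curve over $R$. On each fibre, the Enriques–Severi–Zariski lemma extends them to an isomorphism $P_s\cong P'_s$. It respects framings in the framed case.

**Step 4: the chart.** Take $R=\hat{\mathcal O}_{\Xi,0}$, which is normal. The first coordinate and the universal framed families define an element $\xi$ through (3.3). Step 2 gives a family $\mathcal P$ over $R$. All its fibres are regular, by Lemma 3.1(b).

The cycle of an arc depends only on the sheaf on the formal neighbourhood of $\Sigma$. Hence:

(†) *Along any arc in $\operatorname{Spec}R$ through the generic point, the cycle of $\mathcal P$ is the sum of the cycles of the framed families, read in the chosen coordinates.*

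An arc ending at the closed point shows that the generic instanton number is $k$. Lemma 3.2 gives $f:\operatorname{Spec}R\to\bar U^k_K$. Define $u=u(P,Z)$ as the image of the closed point, and put $R_0=\hat{\mathcal O}_{\bar U^k_K,u}$. By (†), $f^{-1}(M^k)$ is the locus where every framed component lies in $\operatorname{Bun}^{m_i}$.

We must show that $R_0\to R$ is an isomorphism. The construction commutes with field extension, so assume $K$ algebraically closed. Both rings are normal domains of dimension $\dim M^k$.

*The map is finite.* Suppose $f(s)=u$. By (†), all framed components of $s$ equal $0$. On the closed subscheme $H^1(\operatorname{ad}P)\times\{0\}$ the $r_i(\xi)$ are trivial, so $\xi$ extends to a deformation of $P$ on all of $Y$. By (3.1) this is the universal deformation, and by Step 3 its fibre at $s$ is $P_s$.

But $\operatorname{ad}P_s\cong\operatorname{ad}P$ geometrically, and the adjoint map is quasi-finite. So $s$ is the closed point. Completeness now implies that $R$ is finite over $R_0$. Equality of dimensions gives $R_0\subset R$.

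*The map has degree one.* Let $R'$ be the normalization of $R_0$ in a Galois closure of the extension of fraction fields. Let $g_1,g_2:R\to R'$ be $R_0$-embeddings. The two pullbacks of $\mathcal P$ have isomorphic generic fibres, because $M^k$ is a fine moduli space.

This isomorphism extends by Lemma 3.1(a). It is the identity on the special fibre because $\operatorname{Aut}P=1$. Thus $g_1^*\xi=g_2^*\xi$. By (3.3), the $H^1$-coordinates of $g_1$ and $g_2$ agree. By Step 3, their maps to each $\mathcal U^{m_i}$ agree at the generic point, and hence everywhere. So $g_1=g_2$.

Normality gives $R_0=R$, which proves (a).

**Step 5: arcs.** Take an arc with regular special fibre $P$, and apply Steps 1 and 2 at the support of its cycle. We obtain framed arcs with trivial special fibres and some generic charges $m_i$. The cycle of the original arc is therefore $2h\sum m_ip_i$.

The framed arcs define maps to the $\mathcal U^{m_i}$ with limit $0$. By Lemma 3.1(a), they are the pullbacks of the universal framed families. Together with the $H^1$-coordinate, these maps define a map to $\operatorname{Spec}R$ that pulls $\xi$ back to the completion of our arc. By Step 3, the limit of our arc in $\bar U^k$ is $u(P,\sum m_ip_i)$.

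Conversely, a $K[[t]]$-point with limit $u(P,Z)$ lifts to $\operatorname{Spec}R$ by (a). If it is generically in $M^k$, the pullback of $\mathcal P$ is the required arc. ∎

By (b), $u(P,Z)$ is independent of all choices. By (b) and Lemma 3.1(a), it determines $(P,Z)$. Define $U^k\subset\bar U^k$ to be the set of these points.

**Corollary 3.4.** *(a) The set $U^k$ is open, and the universal bundle extends to a family over it.*

*(b) The bijection $U^k\to\coprod_mM^{k-m}\times\operatorname{Sym}^mY$ is an isomorphism on the pieces of a finite stratification.*

*(c) For $x_0\in Y$, adding $jx_0$ to the cycle defines a finite injective morphism $i_j:U^{k-j}\to U^k$.*

*Proof.* (a) In Step 4, the complement of $f^{-1}(M^k)$ has codimension at least two. So the direct image of the universal adjoint bundle to $Y\times\bar U^k$ pulls back to $\mathcal A$ under the flat map $f$. It therefore defines a family near $u$. Nearby fibres are regular, so nearby points lie in $U^k$ by Proposition 3.3(b).

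(b) The graph is defined by two constructible conditions: $P\cong P_u$, and $u$ lies over $(\operatorname{ad}P,2hZ)\in N^k$. In characteristic zero, a bijection with constructible graph is a piecewise isomorphism.

(c) Let $\Omega$ be the closure in $U^k$ of the locus with $Z=jx_0$. By the local model and (†), it has pure dimension $\dim M^{k-j}$. It contains every $(P,Z+jx_0)$, because for $m\ge j$ dilation contracts the corresponding nonempty locus in $\mathcal U^m$ to $0$.

Pulling the universal family back to the normalization $\tilde\Omega$ gives $g:\tilde\Omega\to U^{k-j}$, by Lemma 3.2 and Proposition 3.3(b). If $g(w)=(P,Z)$, then $w$ lies over $(P,Z+jx_0)$. To see this, take an arc through $w$ and a generic point. Choose a quotient of its generic adjoint bundle of length $2hj$ supported at $x_0$. The kernel of the flat limit of this quotient computes the limit in $N^k$, and its cycle is $2h(Z+jx_0)$.

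So $g$ is quasi-finite, birational and surjective. It is an isomorphism by Zariski's main theorem, and $i_j$ is the normalization map of $\Omega$. ∎

Artin approximation [Ar, Cor. 2.6] turns Proposition 3.3(a) into the étale local description in Theorem 2(i). We also need to control monodromy.

Let $J_m$ be the graded stalk cohomology of $\mathcal I_{\mathcal U^m}$ at $0$, with $J_0=\mathbb Q$. Consider the stratum of a symmetric product where the cycle has $n_m$ points of multiplicity $m$. Let $\mathcal J$ be the graded variation on it associated with the permutation action of $\prod\mathfrak S_{n_m}$ on $\bigotimes J_m^{\otimes n_m}$, with Koszul signs.

**Lemma 3.5.** *On the pieces of a finite stratification of $U^k$, the class of $\mathcal I_{U^k}$ in the Grothendieck group of mixed Hodge modules is $[\mathcal J]$.*

*Proof.* By noetherian induction, it suffices to compare cohomology sheaves generically on an irreducible subvariety $S$ of a stratum. Let $(P,Z)$ be its generic point. The variety $\prod_i\operatorname{Res}_{K_i/\mathbb C(S)}P|_{p_i}$ is geometrically irreducible, since $G$ is connected. Proposition 3.3 applies over its function field.

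Apply Artin approximation and spread out. After shrinking $S$, we obtain a smooth surjection $S'\to S$ with connected fibres, with $S'$ smooth. We also obtain a common étale neighbourhood, with a section over $S'$, of the graph in $U^k\times S'$ and the zero section in $\Xi_{S'}$.

Intersection complexes commute with smooth pullback and products. So the two variations become isomorphic on $S'$. The isomorphism descends because the fibres are connected. ∎

## 4. Proof of Theorem 2

### 4.1 The blowdown morphism

Fix a bound on the instanton number. The bundles $\hat P$ with regular descent $P$ then form a bounded family, by (2.1). We have
$$\operatorname{Aut}\hat P\subset\operatorname{Aut}P=1,\qquad H^0(\operatorname{ad}\hat P\otimes\omega_{\hat X}(E))\subset H^0(\operatorname{ad}P\otimes\omega_X)=0. \tag{4.1}$$
A proper parabolic subsheaf of $\operatorname{ad}\hat P$ has $\phi^*H$-degree at most $-1$. Its degree for a fixed ample class $H'$ is uniformly bounded above. So all these bundles are regular for the polarization $n\phi^*H+H'$, with $n\gg0$.

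Apply §3 to $\hat X$ with this polarization. Restricting the universal family to $\hat X\setminus E$ gives a family on $X$. Let $\hat U_a^k$ be the locus where the type is $a$ and the descent is regular. It is open by Lemma 3.1(b), and has the points listed in Theorem 2.

By (4.1) and Serre duality, $H^2(\operatorname{ad}\hat P(-E))=0$. So restriction to $E$ is a smooth map of moduli stacks, and a general $\hat P$ has splitting type $\lambda_a$ on $E$. For such a bundle, $k(\hat P)-k(P)=k_a$ by Proposition 2.2.

Lemma 3.2 and Proposition 3.3(b) now give $\pi:\hat U_a^{k+k_a}\to U^k$. Cycles are local away from $x_0$ and the total instanton number is fixed. This gives the stated formula for $\pi$.

It suffices to test properness on arcs whose generic point lies in the dense open locus just described. Suppose such a generic point $\hat P$ is given, and that its descent extends to an arc on $X$ with regular fibres. The two glue to a bundle on $\hat X_{K[[t]]}$, defined outside the special copy of $E$ and finitely many points.

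The local ring at the generic point of that copy of $E$ is regular of dimension two, so the bundle extends there [CS]. We obtain an arc on $\hat X$ whose special fibre has regular descent. Its limit lies in $\hat U_a^{k+k_a}$. Hence $\pi$ is proper, and therefore projective. This completes part (i).

### 4.2 The shape of the decomposition

In the ring of series over the Grothendieck ring of mixed Hodge structures, put
$$\mathbf B_a=\sum_k[H_c^*(F_a^k)]q^k,\qquad \mathbf J_C=\sum_m[H^*_c(\operatorname{Sym}^mC,\mathcal J)]q^m .$$
The second expression is summed over the multiplicity strata. Cutting $E$ into a point and a line gives $\mathbf J_E=\mathbf J_{\rm pt}\mathbf J_{\mathbb A^1}$. Define $\mathbf v_{a,j}$ by
$$\mathbf B_a\mathbf J_{\mathbb A^1}=\sum_{j\ge0}\mathbf v_{a,j}\,q^{k_a+j}.$$

Let $\mathcal K=R\pi_*\mathcal I_{\hat U_a^{k+k_a}}$. Consider the locus of points $(P,Z'+nx_0)$ with $x_0\notin Z'$. By (2.1) and Corollary 3.4(b), its preimage is piecewise the union, over $j+m=n$, of the product of $\operatorname{Sym}^mE$ with an $F_a^{k_a+j}$-bundle having structure group $G$.

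By Lemma 3.5, the class of $\mathcal K$ on this locus is $[\mathcal J(Z')]$ times the coefficient of $q^{k_a+n}$ in $\mathbf B_a\mathbf J_E$. The class of $i_{j*}\mathcal I_{U^{k-j}}$ there is $[\mathcal J(Z')][J_{n-j}]$, which is zero if $j>n$. Therefore
$$[\mathcal K]=\sum_j\mathbf v_{a,j}\,[i_{j*}\mathcal I_{U^{k-j}}]. \tag{4.2}$$

By Saito's decomposition theorem [Sa], $\mathcal K\cong\bigoplus_w{}^p\mathcal H^w(\mathcal K)[-w]$, where ${}^p\mathcal H^w(\mathcal K)$ is semisimple of weight $w$. So no cancellation occurs in $[\mathcal K]$, and this class determines $\mathcal K$.

Since $i_j$ is finite and injective, $i_{j*}\mathcal I_{U^{k-j}}$ is the intersection complex of its image. Tensoring the summand for one component with a simple Hodge structure gives a shifted simple Hodge module. These modules are pairwise distinct. Comparing multiplicities in (4.2) gives
$$\mathcal K\cong\bigoplus_ji_{j*}\mathcal I_{U^{k-j}}\otimes V_{a,j}. \tag{4.3}$$
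Here, whenever $U^{k-j}\neq\emptyset$, $V_{a,j}$ is a graded Hodge structure of class $\mathbf v_{a,j}$ that is pure of weight $w$ in degree $w$.

### 4.3 The multiplicities

If $X$ has no regular bundles, there is nothing to prove. Otherwise every $j$ occurs in (4.3) for a suitable $k$.

Put $\mathsf J=\sum_me(J_m)q^m$. For a series $f=\prod(1-x^sy^tq^n)^{-c_{s,t,n}}$, write $f^{L}=\prod(1-Lx^sy^tq^n)^{-c_{s,t,n}}$. The equivariant Hodge polynomials of configuration spaces [Ge] give $e(\mathbf J_{\mathbb A^1})=\mathsf J^L$. With (2.2), this yields
$$\sum_je(V_{a,j})q^{k_a+j}=\mathsf B_a\,\mathsf J^L. \tag{4.4}$$
On the other hand, the definitions give $\mathsf V_a=\mathsf B_a\,(\mathsf J^\circ)^L$, where
$$\mathsf J^\circ=\prod_{n\ge1}\frac{\prod_{\operatorname{ht}\alpha\ge2}(1-L^{-\operatorname{ht}\alpha}Q^{n\nu_\alpha})}{\prod_{\operatorname{ht}\alpha\ge1}(1-L^{-1-\operatorname{ht}\alpha}Q^{n\nu_\alpha})}.$$
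It remains to prove $\mathsf J=\mathsf J^\circ$. We use a degree bound and duality.

*Degree bound.* Let $m\ge1$. The translation orbit of $0\in\mathcal U^m$ has codimension $2hm-2>0$. The support condition for intersection complexes places $J_m$ in degrees less than $2hm-2$, and weights of stalks are at most their degrees. So every monomial of $e(J_m)$ has total degree less than $2hm-2$ in $x,y$. The coefficient of $q^m$ in $\mathsf J^\circ$ satisfies the same bound, since each factor involves $L^{-c}Q^n$ with $c\ge2$.

*Duality.* Take $a=0$. Since $\dim\hat U_0^k-\dim U^{k-j}=2hj$, Verdier duality applied to (4.3) gives
$$e(V_{0,j})(x,y)=L^{2hj}\,e(V_{0,j})(x^{-1},y^{-1}).$$
The coefficient of $q^j$ in $\mathsf V_0$ has the same symmetry, by the substitution $\lambda\mapsto-\lambda$.

Suppose now that $\mathsf J-\mathsf J^\circ=\delta q^m+O(q^{m+1})$, with $m\ge1$. Then
$$\mathsf B_0\mathsf J^L-\mathsf V_0=L\delta\,q^m+O(q^{m+1}).$$
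Every monomial of $L\delta$ has total degree less than $2hm$. By duality, its set of total degrees is symmetric about $2hm$. So $\delta=0$, and by induction $\mathsf J=\mathsf J^\circ$.

The series (4.4) is therefore $\mathsf V_a$. Its coefficients are polynomials in $L$. By purity,
$$V_{a,j}\cong\bigoplus_c\mathbb Q(-c)[-2c]^{\oplus b_{j,c}}.$$
Substituting in (4.3) proves Theorem 2. ∎

The identity $\mathsf J=\mathsf J^\circ$ also gives the intersection cohomology stalks of the framed Uhlenbeck spaces. These were first computed in [BFG] by a different method, and that computation was not used above.
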